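\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\H}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{\bar{\mathbf n}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Hybrid sup-norm bounds for arbitrary level]{Hybrid sup-norm bounds for cusp forms of arbitrary level, with a saving from the powerful part}
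\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $L^2$-normalized Hecke--Maass newforms of any level $N$ and any Laplace eigenvalue $\lambda$, we prove that $\|f\|_\infty\ll_\epsilon N^{-1/4+\epsilon}\lambda^{5/24+\epsilon}$. We save a further power of any suitably factorable square divisor of $N$, uniformly in the rest of the level. The proof uses theta series and no amplifier.
\end{abstract}
\maketitle

\section{Introduction}
Iwaniec and Sarnak \cite{IS} showed that on a fixed arithmetic surface, $L^2$-normalized Hecke--Maass cusp forms of eigenvalue $\lambda$ are $O_\epsilon(\lambda^{5/24+\epsilon})$. We study how this bound depends on the surface.

Throughout, $f$ is a Hecke--Maass cuspidal newform of level $N$, trivial character and eigenvalue $\lambda$, of norm one in $L^2(\Gamma_0(N)\backslash\H,\,y^{-2}dx\,dy)$. Let $N_0^2$ be the largest square dividing $N$. The first power saving in the level, for squarefree $N$, is due to Blomer and Holowinsky \cite{BH}. Later work gave the following bounds for $\|f\|_\infty$, up to factors $(N\lambda)^\epsilon$.
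\begin{itemize}
\item $O_\lambda(N^{-1/6})$ for squarefree $N$ (Harcos and Templier \cite{HT}), refined to $O(N^{-1/6}\lambda^{5/24})$ by Templier \cite{T}.
\item $O_\lambda(N^{-1/12})$ for all $N$ (Saha \cite{S1}).
\item $O((NN_0)^{-1/6}\lambda^{5/24})$ for all $N$ (Saha \cite{S2}).
\item $O_\lambda(N^{-1/4})$ for squarefree $N$ (Khayutin, Nelson and Steiner \cite{KNS}). Steiner \cite{St} made the dependence on $\lambda$ polynomial.
\item $O_p(N^{-7/24}\lambda^{5/24})$ for $N=p^{4n}$ (Assing and Toma \cite{AT}), following work of Hu and Saha \cite{HS} on compact quotients.
\end{itemize}

We obtain the level exponent of \cite{KNS} and the spectral exponent of \cite{IS} simultaneously, for every level. We also save a further power of the square part of $N$ when that part factors well.

\begin{theorem}\label{main}
Let $f$ be as above and let $\epsilon>0$.
\begin{enumerate}
\item For all $N$ and $\lambda$,
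$$\|f\|_\infty\ll_\epsilon (N\lambda)^\epsilon N^{-1/4}\lambda^{5/24}.$$
\item Let $b,q,r$ be odd and pairwise coprime, with $r$ squarefree and $b^6q^2r^2\mid N$. Then
$$\|f\|_\infty\ll_\epsilon (N\lambda)^\epsilon N^{-1/4}\lambda^{5/24}\,b^{-1/4}\Big(\frac1q+\frac qr\Big)^{1/4}.$$
\end{enumerate}
\end{theorem}

Call an integer $y$-smooth if it has no prime factor larger than $y$, where $y\ge1$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $D=b^6s^2$ be an odd divisor of $N$, where $s$ is squarefree, $y$-smooth and prime to $b$. Then
$$\|f\|_\infty\ll_\epsilon (N\lambda)^\epsilon y^{1/6}D^{-1/24}N^{-1/4}\lambda^{5/24}.$$
\item Let $P$ be any odd, powerful, $y$-smooth divisor of $N$. Then
$$\|f\|_\infty\ll_\epsilon (N\lambda)^\epsilon y^{1/6}P^{-1/60}N^{-1/4}\lambda^{5/24}.$$
\end{enumerate}
\end{corollary}

\begin{remark}
If the surface is given volume one, the first bound of the corollary becomes $y^{1/6}(N/D)^{1/4}(D\lambda)^{5/24}$. So $D$ behaves like the eigenvalue, whatever the cofactor is. We get $N^{-7/24+\epsilon}\lambda^{5/24+\epsilon}$ for all odd sixth powers, and for squares of odd squarefree $N^\epsilon$-smooth numbers. For cubes of such numbers the level exponent is $-5/18$.
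\end{remark}

We now describe the method. As in \cite{KS,KNS}, we bound $|f(z)|^2$ by the inner product of a cusp form with a quaternary theta series. The relevant order has essentially the group $\Gamma_0(N;M)$ of \cite{S1} as its unit group, with $M=bq$. Following Nelson \cite{N1,N2}, we factor the series as $\theta_1\theta_3$, a unary series times a ternary one, and group $\theta_1$ with the cusp form. We bound the norm of $\theta_3$ by counting on a Siegel domain chosen as in \cite{KNS}.

The saving comes from the other factor. Put $K\approx\lambda^{1/6}$. The series $\theta_3$ sees only one in $(KM)^2$ of the Fourier coefficients of $f\bar\theta_1$, and we show that these coefficients carry no more than their share of the norm. At infinity and at $b$ this is an orthogonality statement about localized vectors. It holds up to the cube root of the spectral parameter, a threshold familiar from \cite{BR}. At $q$ there is no such orthogonality, and we borrow it from the primes dividing $r$. This step is modelled on the $q$-analogue of van der Corput's method \cite{HB}. It is also related to the saving that a square factor of the level produces in \cite{NPS}. The idea of bounding $|f(z)|^2$ by a local average of $|f|^2$ also appears in \cite{Y}.

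The natural target for the method is $N^{-1/4}N_0^{-1/12}\lambda^{5/24}$ for every $N$, and we fall short of it. For example, when $N_0$ is prime we save nothing over part (1) of the theorem. For squarefree $N$ and bounded $\lambda$ we do not improve on \cite{KNS}.

\subsection*{Notation and standard facts}
\begin{itemize}
\item We fix $b,q,r$ as in the theorem; part (1) is the case $b=q=r=1$. Put
$$M=bq,\qquad m=N/M^2,\qquad K=\max(1,\lambda^{1/6}),\qquad Z=(2NK)^\epsilon.$$
Selberg's bound $\lambda\ge3/16$ gives $\lambda\asymp K^6$. We write $A\prec B$ for $A\ll_\epsilon Z^{O(1)}B$. A quantity is \emph{negligible} if it is $O_{A,\epsilon}(Z^{-A})$ for every $A$.

\item A \emph{bump} is a function that lies in a bounded subset of $C_c^\infty(\R^n)$ independent of all parameters. By Fourier series, a bump in several variables is a sum $\sum c_i\Psi_i$, with $\sum|c_i|\ll1$, of products $\Psi_i$ of bumps in fewer variables.

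\item We put $\bn(x)=\mat1x01$, $\bl(x)=\mat10x1$, $\ba(y)=\mat y001$ and $\bd(y)=\mat y00{1/y}$, and $\bk(\vartheta)$ is rotation by $\vartheta$. The standard character of $\A/\Q$ is $\psi$, and $e(x)=e^{2\pi ix}$. The sets $\Z_p^\times$, $\GL_2(\Z_p)$, $[\SL_2]=\SL_2(\Q)\backslash\SL_2(\A)$ and $[\PGL_2]$ have volume one. A hat denotes closure in the finite adeles.

\item Let $\pi=\otimes\pi_v$ be the representation generated by $f$, and let $S=\{\infty\}\cup\{p\mid N\}$. For $v\in S$ we realize $\pi_v$ in its Kirillov model, which is unitary for the norm of $L^2(\Q_v^\times)$, and we write $W(y)=W(\ba(y))$. For $W=\otimes_{v\in S}W_v$, let $\varphi_W$ be the cusp form with these Whittaker components in $S$ and the spherical ones with $W_p(1)=1$ elsewhere.

\item Let $\mathcal L$ be the residue at $s=1$ of $\sum_{(n,N)=1}\lambda_f(n)^2n^{-s}$. Then $\|\varphi_W\|^2\asymp\mathcal L\|W\|^2$ on $[\PGL_2]$. By \cite{HL} and \cite{I},
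\begin{equation}\label{HL}
\mathcal L^{-1}\prec1,\qquad \sum_{(n,N)=1}\lambda_f(n)^2n^{-1-\epsilon}\prec1.
\end{equation}

\item For a rational quadratic space with form $Q$, let $\omega$ be the Weil representation of the metaplectic cover of $\SL_2(\A)$. The element $\bn(x)$ acts as multiplication by $\psi(xQ)$. Up to scalars of modulus one, $\bd(y)$ acts by unitary dilation and the Weyl element by Fourier transform. We put $\theta(\Phi)(h)=\sum_\alpha\omega(h)\Phi(\alpha)$, summed over rational vectors. All our integrands descend to $[\SL_2]$, so we omit the cover from the notation.
\end{itemize}

\section{Newvectors at the ramified primes}
In this section $p^k\,\|\,N$ with $k\ge2$. The central character is trivial, so the newvector of $\pi_p$ is $v^\circ=1_{\Z_p^\times}$.

\begin{proposition}\label{eigen}
Let $\ell>1$ be a power of $p$ with $\ell^3\mid N$. Let $\mathfrak J$ be the lattice of matrices
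$$x=\begin{pmatrix}\ell x_0&x_1/\ell\\ Nx_2/\ell&\ell x_3\end{pmatrix},\qquad x_i\in\Z_p,$$
and put $v_u=1_{u+\ell\Z_p}$ for $u\in\Z_p^\times$. There is $\Delta\in\Z_p^\times$ such that
$$\pi_p(1+x)v_u=\psi_p\big((ux_1+\Delta u^{-1}x_2)/\ell\big)v_u\qquad(x\in\mathfrak J).$$
\end{proposition}

\begin{lemma}\label{spread}
\begin{enumerate}
\item The vector $v^\circ$ is a sum of $p^{k-2}(p-1)$ eigenvectors of $\bl(p\Z_p)$ with equal norms and distinct characters. It is not fixed by $\bl(p^{k-1}\Z_p)$.
\item It lies in a subspace $\sigma_p$ of dimension at most $p^{k-2}(p+1)$ that is stable under $\ba(p)^{-1}\GL_2(\Z_p)\ba(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The analogues of (1) for $\bn(p^{1-k}\Z_p)$ and $\bn(p^{-1}\Z_p)$ are clear in the Kirillov model. Conjugating by the Atkin--Lehner element, which fixes $v^\circ$ up to sign, gives (1).

For (2), take the vectors fixed by the principal congruence subgroup of level $p^{k-1}$ in the given group. In any irreducible representation, the fixed space of level $p^j$ has dimension at most $p^{j-1}(p+1)$; see \cite{C}.
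\end{proof}

\begin{proof}[Proof of Proposition \ref{eigen}]
Let $E$ be the order $\mat{\Z_p}{\ell^{-1}\Z_p}{N\ell^{-1}\Z_p}{\Z_p}$. The group $1+\ell E$ is normal in $E^\times$ and fixes $v^\circ$. Each $v_u$ is a combination of translates of $v^\circ$ by $\bn(\ell^{-1}\Z_p)$, so it is fixed too.

Since $\ell^3\mid N$, we have $\mathfrak J^2\subset\ell E$. Hence $1+\mathfrak J$ acts on the fixed space of $1+\ell E$ through the abelian group $\mathfrak J/\ell E$. In this space, a vector on which $\bn(x_1/\ell)$ acts by $\psi_p(ux_1/\ell)$ is supported on $u+\ell\Z_p$ and constant there. So $\C v_u$ is stable under $1+\mathfrak J$.

Define $\Delta\in\Z_p$ by the case $u=1$. Conjugation by $\ba(u)$ gives the formula for all $u$. If $p\mid\Delta$, then $\bl(p^{k-1}\Z_p)$ fixes $v^\circ$, contrary to the lemma.
\end{proof}

\section{A theta identity}
Let $\varphi\in\pi$ be the adelization of $f(z/M)$, scaled to have norm one. Then
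\begin{equation}\label{norm}
\|f\|_\infty\ll N^{-1/2}\sup_{g\in\SL_2(\R)}|\varphi(g)|.
\end{equation}
We fix $g\in\SL_2(\R)$ for the rest of the paper. Let $V$ be the space of traceless rational matrices, with $Q=\det$ and $B(\alpha,\beta)=Q(\alpha+\beta)-Q(\alpha)-Q(\beta)$. We use two systems of coordinates:
$$\alpha=\begin{pmatrix}\alpha_0&\alpha_1\\ m\alpha_2&-\alpha_0\end{pmatrix},\qquad g^{-1}\alpha g=\begin{pmatrix}x_1&x_2+x_0\\ x_2-x_0&-x_1\end{pmatrix}.$$
Thus $Q=-\alpha_0^2-m\alpha_1\alpha_2=x_0^2-x_1^2-x_2^2$. We write $x(\alpha)=(x_0,x_1,x_2)$. Let $L$ be the lattice given by $2\alpha_0,\alpha_1,\alpha_2\in\Z$. For $\iota\in\{0,1\}$, let $L_\iota$ be the subset with $2\alpha_0\equiv\iota\pmod2$.

We consider Schwartz functions on $\A$, with the form $t^2$, and on $V(\A)$, of the shape
\begin{equation}\label{test}
\phi=\phi_\infty\otimes1_{\iota/2+\hat\Z},\qquad \Phi=\Psi(Kx_0,K^3x_1,K^3x_2)\otimes1_{M\hat L_\iota}.
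\end{equation}
Here $\phi_\infty$ and $\Psi$ are bumps, and $\phi_\infty$ is supported in $[1/2,2]$. Define $W^0$ by taking $W^0_p=1_{\Z_p^\times}$ for $p\mid N$, and for $W_\infty^0$ a fixed bump supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.

\begin{proposition}\label{lower}
For suitable $\phi,\Phi$ as in \eqref{test},
$$|\varphi(g)|^2\prec NMK^7\Big|\int_{[\SL_2]}\theta(\phi)\theta(\Phi)\overline{\varphi_{W^0}}\Big|.$$
\end{proposition}

The next lemma is a form of Shimizu's correspondence \cite{Sh}.

\begin{lemma}\label{shimizu}
Let $\mathcal F=\otimes\mathcal F_v$ be a Schwartz function on $(M_2(\A),\det)$, with $\mathcal F_p=1_{M_2(\Z_p)}$ for $p\notin S$. Suppose that $k(x)=\mathcal F_S(x)\overline{W^0(\det x)}|\det x|$ has compact support in $\GL_2(\Q_S)$. Then
$$\int_{[\SL_2]}\theta(\mathcal F)\overline{\varphi_{W^0}}=c\,\mathcal L\sum_v(\pi(k)v)(1)\overline{v(1)}.$$
Here $c>0$ is absolute, and $v$ runs over an orthonormal basis of the part of $\pi$ that is spherical outside $S$.
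\end{lemma}
\begin{proof}
Let $C(y)$ be the constant term of the integrand at $\bd(y)$, and put $I(s)=\int_{\Q^\times\backslash\A^\times}C(y)|y|^{2s}d^\times y$. The integrand on $[\SL_2]$ decays rapidly, so $I$ is holomorphic for $\Re s>0$. Closed horocycles equidistribute, so as $s\to0^+$ the product $sI(s)$ tends to a fixed positive multiple of the left side.

Extend $k$ to $\GL_2(\A)$ by the same formula, using the spherical Whittaker functions outside $S$. Parseval's identity gives $C(y)=\sum_{\gamma\in\GL_2(\Q)}k(y\gamma)$. For large $\Re s$, then, $I(s)$ is the value at $(1,1)$ of the automorphic kernel of $k|\det|^s$ on $[\PGL_2]$.

In the spectral expansion of this kernel, a representation $\sigma$ contributes
$$\frac{L^S(1+s,\sigma\times\pi)}{\zeta^S(2+2s)}\sum_{v\in\sigma}\big(\sigma_S(k|\det|^s)v\big)(1)\overline{v(1)}.$$
The sum over $v$ is entire in $s$ and decays rapidly in the spectral parameter, while the $L$-function grows polynomially. The expansion therefore continues to a neighbourhood of $s=0$. Only $\sigma=\pi$ has a pole there, and taking its residue proves the lemma.
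\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
At the finite places take $\mathcal F=1_{\hat{\mathcal O}}$, where
$$\mathcal O=\Z+M\begin{pmatrix}\Z&\Z\\ m\Z&\Z\end{pmatrix}=\bigsqcup_{\iota}\big((\iota/2+\Z)+ML_\iota\big).$$
This order has index $NM$ in $M_2(\Z)$, and $\hat{\mathcal O}^\times$ fixes $\varphi$. The finite part of $\pi(k)$ is the projection onto the $\hat{\mathcal O}^\times$-fixed vectors, multiplied by a volume whose reciprocal is $\prec NM$.

Write elements of $\SL_2(\R)$ as $t+\alpha$ with $\alpha$ traceless. Let $\kappa\ge0$ have integral one, vanish for $t\le0$, and for $t>0$ be a constant multiple of $\kappa_0(Kx_0,K^3x_1,K^3x_2)$. Here $\kappa_0$ is a fixed radial bump of small support. Then $\kappa$ is invariant under inversion and under conjugation by $g\,\mathrm{SO}(2)g^{-1}$. So $\pi(\kappa)$ is self-adjoint and has $\pi(g)\varphi$ as an eigenvector. The eigenvalue is an average of the spherical function over a ball whose radius is a small multiple of $K^{-3}$. As $\lambda\le K^6$, it is at least $1/2$.

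In the coordinates $(Kx_0,K^3x_1,K^3x_2)$, the group law has bounded derivatives near the origin, uniformly in $K$. Hence $\kappa*\kappa$ is $K^7$ times a bump in these coordinates. Take
$$\mathcal F_\infty(\gamma)=\chi(\det\gamma)\,(\kappa*\kappa)\big(\gamma/\sqrt{\det\gamma}\big),$$
where $\chi\ge0$ is a fixed nonzero bump on $[1,2]$.

Now $\pi(k)$ is a positive operator with eigenvector $\pi(g)\varphi$. Lemma \ref{shimizu} and \eqref{HL} give $|\varphi(g)|^2\prec NM\int\theta(\mathcal F)\overline{\varphi_{W^0}}$. Finally, $K^{-7}\mathcal F_\infty$ is a bump in $(t,Kx_0,K^3x_1,K^3x_2)$, and we separate $t$ from the other variables.
\end{proof}

\section{Heights and almost orthogonality}
Let $X$ be a positive integer and let $Y\ge1$. Put $\mathcal K(X)=\ba(X)^{-1}\SL_2(\hat\Z)\ba(X)$. For $h\in\SL_2(\Q)h_\infty\mathcal K(X)$ with $h_\infty\in\SL_2(\R)$, define
$$\hgt_{X,Y}(h)=\max_{\gamma\in\SL_2(\Z)}\Im\,\gamma\big(X\cdot h_\infty(iY^2)\big).$$
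This function is right invariant under $\mathcal K(X)$. Right translation by the real matrices $\bn(Y^2s)$ or $\bl(s/Y^2)$, with $s\ll1$, changes it by a bounded factor. If $X'\mid X$ and $Y'\le Y$, then
\begin{equation}\label{compare}
\hgt_{X,Y}\le (X/X')(Y/Y')^2\hgt_{X',Y'}.
\end{equation}
The quotient $[\SL_2]$ is covered by the Siegel set of elements
\begin{equation}\label{siegel}
h=\bn(x)\,\big[\bd(\sqrt{v/X})\,\bk(\vartheta)\,\bd(Y)^{-1}\big]_\infty\,k,\qquad x\in\A/\Q,\quad v\ge\tfrac12,\quad k\in\mathcal K(X).
\end{equation}
On this set $\hgt_{X,Y}(h)\asymp v$, and the measure is $\asymp v^{-2}dx\,dv\,d\vartheta\,dk$, where $dk$ has mass one.

We shall use two standard properties of the Weil representation.
\begin{itemize}
\item[(W1)] Let $\Lambda$ be a lattice on which $Q/X$ is integral, and let $\Lambda^*$ be its dual for $B/X$. Then $\mathcal K(X)$ acts unitarily on the functions on $\hat\Lambda^*/\hat\Lambda$. If $p$ is odd and $\Lambda_p=\Lambda_p^*$, then $\mathcal K(X)_p$ sends the indicator of any coset of $\Lambda_p$ to a function whose modulus is again such an indicator.
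\item[(W2)] Over $\R$, if $\Psi$ is a bump and $c$ is any vector, then
$$\omega(\bk(\vartheta))\,\Psi(\cdot-c)=e\big(\pm\sin\vartheta\,B(c,\cdot)\big)\,\Psi'(\cdot-c\cos\vartheta),$$
where $\Psi'$ lies in a bounded set of Schwartz functions.
\end{itemize}
The statements about translates hold because $\omega$ normalizes the action of the Heisenberg group.

Eigenvectors of a compact group with distinct characters are orthogonal for every weighted $L^2$-norm whose weight is invariant under that group. At the real place we use the following substitute.

\begin{lemma}\label{orth}
Let $u(s)$ be right translation by a real one-parameter subgroup with generator $\mathcal D$. Let $\|\cdot\|$ be a weighted $L^2$-norm with $\|u(s)F\|\asymp\|F\|$ for $|s|\le1/\delta$. If the real numbers $\nu_j$ are $\delta$-separated, then
$$\Big\|\sum_jF_j\Big\|^2\ll\sum_j\big(\|F_j\|^2+\delta^{-2}\|(\mathcal D-i\nu_j)F_j\|^2\big).$$
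\end{lemma}
\begin{proof}
The left side is $\ll\delta\int_0^{1/\delta}\|\sum_ju(s)F_j\|^2ds$, and
$$u(s)F_j=e^{i\nu_js}\Big(F_j+\int_0^se^{-i\nu_js'}u(s')(\mathcal D-i\nu_j)F_j\,ds'\Big).$$
Apply Minkowski's inequality in $s'$. Then use the mean value theorem $\delta\int_0^{1/\delta}\|\sum e^{i\nu_js}A_j\|^2ds\ll\sum\|A_j\|^2$.
\end{proof}

\section{A cusp form times a unary theta series}
The rule $W\otimes\bar\phi\mapsto\varphi_W\overline{\theta(\phi)}$ defines a continuous $\SL_2(\Q_S)$-equivariant linear map $\Xi\mapsto F(\Xi)$. We view $\Xi$ as a function of $(y,t)\in\Q_S^\times\times\A$. For $x\in\Q_S$, the element $\bn(x)$ multiplies it by $\psi(x(y-t^2))$.

Let $\eta$ be an even real bump, let $\phi$ be as in \eqref{test}, and put
\begin{equation}\label{Xi}
\Xi(y,t)=W^0(y)\overline{\phi(t)}\;\eta\big(K^2(y_\infty-t_\infty^2)\big)\prod_{p\mid M}1_{M^2\Z_p}(y_p-t_p^2).
\end{equation}
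In this section $X=b^4q^2r$ and $Y=K^2$. We write $\hgt_*=\hgt_{X,Y}$ and $\|\Xi\|_*^2=\int_{[\SL_2]}|F(\Xi)|^2\hgt_*^{1/2+\epsilon}$.

\begin{proposition}\label{unary}
We have $\|\Xi\|_*^2\prec(KM)^{-2}(1+q^2/r)$.
\end{proposition}

Let $t_0\in[1/4,3]$. We call a function of $y_\infty$, of $t_\infty$, or of both, \emph{localized at $t_0$} if it is a bump in the variables $K^2(y_\infty-t_0^2)$ and $K^2(t_\infty-t_0)$. If it depends on $y_\infty$, we also require that $y_\infty\asymp1$ on its support.

\begin{lemma}\label{mass}
Suppose that $W_\infty$ is localized at $t_0$, and that $\otimes_{p\mid N}W_p$ is fixed by a principal congruence subgroup of level $N^{O(1)}$. Then
$$\int_{[\SL_2]}|\varphi_W|^2\hgt_*^{1+\epsilon}\prec K^{-2}\prod_{p\mid N}\|W_p\|^2.$$
\end{lemma}
\begin{proof}
Integrate over \eqref{siegel}, apply Parseval in $x$, and extend $v$ to $(0,\infty)$. Write each frequency as $n\xi$, where $n\ge1$ is prime to $N$ and $\xi$ is an $S$-unit. We may replace $k$ by $\bd(u)k$ and average over $u\in\prod_{p\mid N}\Z_p^\times$. The squares have index $\prec1$ in this group. The element $y=n\xi u^2(v/X)_\infty$ of $\Q_S^\times$ has $|y|=nv/X$. So the integral is
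$$\prec\sum_{(n,N)=1}\frac{\lambda_f(n)^2}{n^{1+\epsilon}}\ \sup_{\vartheta,k}\int_{\Q_S^\times}|W'(y)|^2|y|^\epsilon d^\times y,\qquad W'=\pi\big(\bk(\vartheta)\bd(Y)^{-1}k\big)W.$$
Here $\|W'_v\|=\|W_v\|$ for each $v$. On the support of $W'$ we have $\prod_{p\mid N}|y|_p\le N^{O(1)}$. Also $\|yW'_\infty\|\ll K^{O(1)}$, because multiplication by $2\pi iy$ is the action of an element of the Lie algebra. H\"older's inequality therefore removes $|y|^\epsilon$ at a cost $\prec1$. We conclude by \eqref{HL} and the bound $\|W_\infty\|^2\ll K^{-2}$.
\end{proof}

The next lemma is the van der Corput step.

\begin{lemma}\label{sieve}
Fix $\iota$, a class $\tau$ modulo $b^2$, and a function $\phi_\infty$ localized at $t_0$. For $u$ modulo $q^2$ and $c$ modulo $r$, let $\phi_{u,c}$ be the product of $\phi_\infty$ with the indicator of
$$\{t\in\iota/2+\hat\Z:\ t\equiv\tau\ (b^2),\ t\equiv u\ (q^2),\ t\equiv c\ (r)\}.$$
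Then for all $h$ and all complex numbers $a_u$,
$$\sum_{c}\Big|\sum_ua_u\theta(\phi_{u,c})(h)\Big|^2\ll\frac{\hgt_*(h)^{1/2}}{(KM)^2}\Big(1+\frac{q^2}r\Big)\sum_u|a_u|^2.$$
\end{lemma}
\begin{proof}
Write $h$ as in \eqref{siegel} and apply (W1) to $\Lambda=b^2q^2r\Z$. The component of $k$ at $r$ leaves the sum over $c$ unchanged. The component at $q$ replaces $(a_u)$ by a vector $(a'_u)$ of the same norm. The remaining components produce a function bounded by $1$, which confines $t$ to a coset of $\frac12b^2\Z$. By (W2), the left side is
$$\ll\frac{\sqrt{v/X}}{Y}\sum_c\Big(\sum_{t\equiv c\ (r)}|a'_t|\,E(t)\Big)^2,\qquad E(t)=\big(1+|t\sqrt{v/X}-t_1|\big)^{-2},$$
for some $t_1\in\R$, with $t$ running over that coset.

We have $\sqrt{X/v}\ll b^2q\sqrt r$. So the sum of $E$ over a class modulo $r$ is $\ll1+q/\sqrt r$, and its sum over a class modulo $q^2$ is $\ll1+\sqrt r/q$. By Cauchy--Schwarz, the expression above is
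$$\ll\frac{\sqrt v}{K^2b^2q\sqrt r}\Big(1+\frac q{\sqrt r}\Big)\Big(1+\frac{\sqrt r}q\Big)\sum_u|a_u|^2=\frac{\sqrt v}{(KM)^2}\Big(1+\frac q{\sqrt r}\Big)^2\sum_u|a_u|^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{unary}]
We decompose $\Xi$ one set of places at a time.

\emph{The real place.} A partition of unity in $t_\infty$ splits $\Xi_\infty$ into $O(K^2)$ functions localized at points $t_j=j/(8K^2)$. Since the Casimir operator acts on $\pi_\infty$ by a scalar, the generator of $\bl(s)$ acts on functions of $(y,t)$ by
$$\mathcal D=\frac i{2\pi y}\big(\lambda+y^2\partial_y^2\big)+c_0\,\partial_t^2,$$
with $c_0$ an absolute constant. Put $\nu_j=\lambda/(2\pi t_j^2)$. These numbers are separated by $\gg\lambda K^{-2}\asymp K^4$, and the operator $K^{-4}(\mathcal D-i\nu_j)$ preserves localization at $t_j$.

Apply Lemma \ref{orth} with $\delta\asymp K^4=Y^2$, and then separate variables. It remains to prove
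\begin{equation}\label{piece}
\|\Xi'\|_*^2\prec K^{-4}M^{-2}(1+q^2/r),
\end{equation}
where $\Xi'$ has the same finite part as $\Xi$, and $\Xi'_\infty=W_\infty\otimes\bar\phi_\infty$ with both factors localized at some $t_0$.

\emph{The primes dividing $b$.} For $p\mid M$ we have
\begin{equation}\label{XiM}
\Xi_p=\sum_{\tau\in(\Z_p/M^2\Z_p)^\times}1_{\tau^2+M^2\Z_p}\otimes1_{\tau+M^2\Z_p}.
\end{equation}
Let $p\mid b$. Since $b^6\mid N$, the group $\bl(Nb^{-2}\Z_p)$ lies in $\bl(b^4\Z_p)\subset\mathcal K(X)$. It fixes $1_{\tau+b^2\Z_p}$, whose Fourier transform is supported in $b^{-2}\Z_p$. By Proposition \ref{eigen}, the element $\bl(Nx/b^2)$ multiplies the term $\tau$ of \eqref{XiM} by $\psi_p(\Delta x/(\tau^2b^2))$. So the terms $\tau$ and $\tau'$ are orthogonal unless $\tau'\equiv\pm\tau$. At the cost of a factor $2$ for each $p\mid b$, we may take the sum over $\tau$ modulo $b^2$ outside $\|\cdot\|_*^2$.

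\emph{The primes dividing $r$.} Let $p\mid r$, and display only the component at $p$, which is $v^\circ\otimes1_{\Z_p}$. The group $\bl(p\Z_p)\subset\mathcal K(X)$ fixes $1_{\Z_p}$. Let $\mathcal B_p$ be an orthonormal basis of $\sigma_p$. Lemma \ref{spread} gives
$$\|v^\circ\otimes1_{\Z_p}\|_*^2\le\frac2{|\mathcal B_p|}\sum_{v\in\mathcal B_p}\|v\otimes1_{\Z_p}\|_*^2.$$
The Hermitian form $\phi_p\mapsto\sum_v\|v\otimes\phi_p\|_*^2$ does not depend on the basis. It is therefore invariant under $\mathcal K(X)_p$, and in particular under $\bn(p^{-1}\Z_p)$. This last group separates the classes of $t^2$ modulo $p$. Hence
$$\|v^\circ\otimes1_{\Z_p}\|_*^2\le\frac4{|\mathcal B_p|}\sum_{v\in\mathcal B_p}\ \sum_{c\bmod p}\|v\otimes1_{c+p\Z_p}\|_*^2.$$

\emph{Conclusion.} We have shown that $\|\Xi'\|_*^2$ is $\prec$ an average, over unit vectors $v\in\otimes_{p\mid r}\sigma_p$, of
$$\sum_{\tau\bmod b^2}\int_{[\SL_2]}\sum_{c\bmod r}\Big|\sum_{u\bmod q^2}\varphi_{\tau,u,v}\,\overline{\theta(\phi_{u,c})}\Big|^2\hgt_*^{1/2+\epsilon}.$$
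Here $\tau$ and $u$ run over units. The form $\varphi_{\tau,u,v}$ has component $W_\infty$ at infinity, $v$ at $r$, the first factor in \eqref{XiM} at $M$, and $W_p^0$ at the other primes of $N$.

Apply Lemma \ref{sieve} at each $h$, with $a_u=\overline{\varphi_{\tau,u,v}(h)}$. By Lemma \ref{mass}, $\int|\varphi_{\tau,u,v}|^2\hgt_*^{1+\epsilon}\prec(KM)^{-2}$. There are at most $M^2$ pairs $(\tau,u)$, and \eqref{piece} follows.
\end{proof}

\section{Some counting results}
For $d^2\mid m$, put
$$\Lambda_d=\{\alpha\in L:\alpha_0\in(m/d)\Z\},\qquad\Lambda_d^*=\{\alpha\in L:2\alpha_0\in d\Z\}.$$
The form $Q/m$ is integral on $\Lambda_d$, and $\Lambda_d^*$ is its dual for $B/m$. Let $\Omega(\rho)$ be the box $|x_0|\le K^2\rho$, $|x_1|,|x_2|\le\rho$.

\begin{proposition}\label{count}
Let $0<\rho_0\prec\sqrt m$. There is a set $\mathcal E$ of $\prec1$ isotropic lines in $V$ such that $\mathcal R=L\setminus\bigcup_{w\in\mathcal E}w^\perp$ has the following properties.
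\begin{enumerate}
\item $|\mathcal R\cap\Omega(\rho)|\prec1+K^2\rho$ for all $\rho\le\rho_0$.
\item If $d^2\mid m$ and $\alpha\in\mathcal R\cap\Lambda_d^*\cap\Omega(\rho_0)$, then there are $\prec1$ vectors $\beta\in(\alpha+\Lambda_d)\cap\Omega(\rho_0)$ with $Q(\beta)=Q(\alpha)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the span of $L\cap\Omega(\rho)$. These spans are nested, so at most one line and one plane occur. If either is degenerate, it lies in $w^\perp$ for an isotropic line $w$, and we put $w$ in $\mathcal E$. The zero span is trivial, and three cases remain.

If the span is $V$, the number of points is $\ll K^2\rho^3/m\prec K^2\rho$, because $L$ has covolume $\asymp m$.

Suppose that it is a nondegenerate plane. For $\alpha,\beta\in L$, the Gram determinant $4Q(\alpha)Q(\beta)-B(\alpha,\beta)^2$ lies in $m\Z$. For $\alpha,\beta\in\Omega(\rho)$ it is $\ll K^4\rho^4$. So two independent points of the box generate a subgroup of index $\ll K^2\rho^2/\sqrt m$ in the plane lattice. The number of points is bounded by a constant times the largest such index, which is $\prec K^2\rho$.

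Finally, $Q(L)\subset\frac14\Z$ and $Q\ll K^4\rho^2$ on $\Omega(\rho)$. Therefore
\begin{equation}\label{line}
\text{an anisotropic line contains }O(1+K^2\rho)\text{ points of }L\cap\Omega(\rho).
\end{equation}

(2) Put $\xi=\alpha+\beta\in\Lambda_d^*$ and $\zeta=\alpha-\beta\in\Lambda_d$. Then $B(\xi,\zeta)=0$, so $x_0(\xi)x_0(\zeta)\ll\rho_0^2$. Hence there is a power of two $A$, with $K^{-2}\ll A\ll K^2$, such that $x_0(\xi)\ll A\rho_0$ and $x_0(\zeta)\ll\rho_0/A$. There are $\prec1$ pairs $(d,A)$, and we fix one.

Let $\mathbf b_1,\mathbf b_2,\mathbf b_3$ be a reduced basis of $\Lambda_d$ for the norm $\|\cdot\|=\max(A|x_0|,|x_1|,|x_2|)/\rho_0$. Write $\zeta=\sum\zeta_i\mathbf b_i$ and put $\xi_i=B(\xi,\mathbf b_i)/m$. These six integers determine $(\alpha,\beta)$. They satisfy
$$\zeta_i\ll\|\mathbf b_i\|^{-1},\qquad\xi_i\ll\|\mathbf b_i\|\rho_0^2/m,\qquad\sum_i\xi_i\zeta_i=0.$$
In particular $\xi_i\zeta_i\prec1$ for each $i$.

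Suppose that one of these three products is nonzero. Then two of them are, and so five of the six integers are $\prec1$. Thus $(\xi,\zeta)$ lies on one of $\prec1$ lines, along each of which only $\xi$ or only $\zeta$ varies. On such a line $\alpha$ determines $\beta$.

If all three products vanish, then $(\alpha,\beta)$ lies in one of eight three-dimensional spaces on which $Q(\alpha)=Q(\beta)$ identically. If the projection of such a space to $\beta$ is injective, the space is the graph of an isometry, and $\alpha$ again determines $\beta$. Otherwise the space contains a nonzero vector $(w,0)$. Then $Q(w)=0$ and $\alpha\in w^\perp$ throughout the space, and we add the line $\Q w$ to $\mathcal E$.
\end{proof}

\section{The ternary theta series}
Take $\mathcal E$ from Proposition \ref{count}, with $\rho_0$ a sufficiently large constant multiple of $Z\sqrt m$. For a nonzero isotropic vector $w$, put
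$$\theta_w(\Phi)(h)=\sum_{\alpha\in w^\perp/\Q w}\int_\A\omega(h)\Phi(\alpha+uw)\,du.$$
This depends only on the line $\Q w$. We set
$$\theta^*(\Phi)=\theta(\Phi)-\sum_{w\in\mathcal E}\theta_w(\Phi).$$
Integration along $w$ intertwines the Weil representation of $V$ with that of $w^\perp/\Q w$, a line with the form $-s^2$. So $\theta_w(\Phi)$ is a unary theta series, and $\theta^*$ is an equivariant map into automorphic functions.

The product $\theta(\phi)\theta_w(\Phi)$ is a theta series of the split plane $t^2-s^2$. After a partial Fourier transform it has the form $\sum_{v\in\Q^2}\Phi'(vh)$ with $\Phi'$ Schwartz. Unfolding shows that it is orthogonal to cusp forms. Hence
\begin{equation}\label{subtract}
\int_{[\SL_2]}\theta(\phi)\theta(\Phi)\overline{\varphi_{W^0}}=\int_{[\SL_2]}\theta(\phi)\theta^*(\Phi)\overline{\varphi_{W^0}}.
\end{equation}

\begin{proposition}\label{ternary}
Suppose that
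\begin{equation}\label{bulk}
|x_0(w)|\ge K^{-2}\quad\text{for every nonzero isotropic }w\in L.
\end{equation}
Then for $\Phi$ as in \eqref{test},
$$\int_{[\SL_2]}|\theta^*(\Phi)|^2\hgt_*^{-1/2-\epsilon}\prec(NMK^7)^{-1}.$$
\end{proposition}

We first bound the Fourier coefficients that will arise. For integers $j\ll K^2$ and angles $\vartheta$, consider functions
\begin{equation}\label{atom}
\Psi_{j,\vartheta}(x)=e(\pm2j\sin\vartheta\,x_0)\,\Psi'_{j,\vartheta}(x_0-j\cos\vartheta,x_1,x_2),
\end{equation}
where the $\Psi'_{j,\vartheta}$ lie in a bounded set of Schwartz functions. Fix $d$ with $d^2\mid m$, and fix $0<\rho\le\sqrt{2m}$. Write $G(\alpha)=\Psi_{j,\vartheta}(x(\alpha)/\rho)$, and represent each line of $\mathcal E$ by a primitive vector $w\in\Lambda_d$. For $\mu\in\Lambda_d^*/\Lambda_d$ and $n\in\Q$, put
$$R_{j,\vartheta}(\mu,n)=\sum_{\substack{\alpha\in\mu\\Q(\alpha)=n}}G(\alpha)-\sum_{w\in\mathcal E}\ \sum_{\substack{\alpha\in(\mu\cap w^\perp)/\Z w\\Q(\alpha)=n}}\int_\R G(\alpha+uw)\,du.$$

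\begin{lemma}\label{coeff}
If \eqref{bulk} holds, then
$$\sum_j\int_0^{2\pi}\sum_{\mu,n}|R_{j,\vartheta}(\mu,n)|^2d\vartheta\prec1+K^2\rho.$$
\end{lemma}
\begin{proof}
By \eqref{bulk}, every nonzero $\alpha\in L$ has $|x(\alpha)|\gg K^{-2}$. So the points where the argument of $\Psi'_{j,\vartheta}$ exceeds $Z$ contribute negligibly to all the sums below.

On $L$, write $1=1_{\mathcal R}+\sum_{w\in\mathcal E}1_{w^\perp}-\nu$. The function $\nu$ is $\prec1$. It is supported on the $\prec1$ lines $w^\perp\cap w'^\perp$ with $w\ne w'$, and these lines are anisotropic. We treat the terms separately, attaching each integral to its plane $w^\perp$.

\emph{The terms $1_{\mathcal R}$ and $\nu$.} Each pair $(\mu,n)$ receives $\prec1$ non-negligible terms. For $1_{\mathcal R}$ this is Proposition \ref{count}(2). For $\nu$ it holds because $Q$ takes each value at most twice on an anisotropic line. For each $\alpha$ we have
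$$\sum_j\int|G(\alpha)|^2d\vartheta\ll1+\int_\R\ \sum_{|u|<j\ll K^2}\frac{(1+|u-x_0(\alpha)/\rho|)^{-2}}{\sqrt{j^2-u^2}}\,du\prec1.$$
The relevant $\alpha$ lie in $\Omega(O(Z\rho))$. By Proposition \ref{count}(1) and \eqref{line}, there are $\prec1+K^2\rho$ of them.

\emph{The plane $w^\perp$.} For $\alpha\in w^\perp$, define $s=s(\alpha)$ by $[\alpha,w]=2sw$. Then $Q(\alpha)=-s^2$. Each pair $(\mu,n)$ involves at most two classes $\alpha\in(\Lambda_d^*\cap w^\perp)/\Z w$. So it suffices to bound the sum over all classes of
$$T(\alpha)=\sum_j\int\Big|\sum_{u\in\Z}G(\alpha+uw)-\int_\R G(\alpha+uw)\,du\Big|^2d\vartheta.$$
On $w^\perp$ we have $x_0^2+s^2=x_1^2+x_2^2$. We may therefore assume that $s\prec\rho$ and $j\cos\vartheta\prec1$. The latter condition confines $\vartheta$ to a set of measure $\prec(1+|j|)^{-1}$, on which $|j\sin\vartheta|-|j|\prec1$.

Put $y=\rho/|x_0(w)|$. If $y\ge1$, Poisson summation bounds the difference in $T(\alpha)$ by
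$$O_A\Big(y\sum_{l\ne0}\big(1+|ly-2j\sin\vartheta|\big)^{-A}\Big).$$
This is $O(y)$, and it is negligible unless $2|j|-ly\prec1$ for some $l\ge1$. Up to a negligible error, then,
$$T(\alpha)\prec y^2\sum_{1\le l\prec K^2/y}\frac1{ly}\prec\min(y,K^2).$$
If $y<1$, the sum over $u$ is $O(1)$ and the integral is $O(y)$, so $T(\alpha)\prec1$.

Define the positive integer $c$ by $\Lambda_d^*\cap\Q w=\Z w/c$. Each value of $s$ that occurs is taken by exactly $c$ classes. A direct computation gives $[L,L]\subset\Lambda_1\subset\Lambda_d$. Thus $2sw/c=[\alpha,w/c]$ lies in $\Lambda_d$, and $2s\in c\Z$. It follows that there are $\prec\rho$ classes with $0<|s|\prec\rho$. They contribute $\prec K^2\rho$.

The $c$ classes with $s=0$ contribute $\prec1+cy$. For $y\ge1$ this follows from $T(\alpha)\prec y$. For $y<1$ it follows from $\sum_{\alpha\in\Z w/c}|G(\alpha)|\ll1+cy$. Finally, $cy=\rho/|x_0(w/c)|\le K^2\rho$ by \eqref{bulk}.
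\end{proof}

\begin{proof}[Proof of Proposition \ref{ternary}]
We now take $X=N$ and $Y=K^3$. By \eqref{compare}, $\hgt_{N,K^3}\le K^2m\hgt_*$. It is therefore enough to bound
$$\|\Phi\|_\circ^2=\int_{[\SL_2]}|\theta^*(\Phi)|^2\Big(1+\frac{\hgt_{N,K^3}}{K^4m}\Big)^{-1/2-\epsilon}.$$

The group $\bn(N^{-1}\hat\Z)\subset\mathcal K(N)$ splits $1_{M\hat L_\iota}$ into orthogonal pieces, according to the class $D$ of $(2\alpha_0)^2$ modulo $4m$. Let $d^2$ be the largest square dividing $(D,m)$. Then $(D/d^2,m/d^2)$ is squarefree. So $D/d^2$ has $\prec1$ square roots modulo $4m/d^2$, and the piece is a union of $\prec1$ sets $M\hat\mu$ with $\mu\in\Lambda_d^*/\Lambda_d$.

At infinity, a partition of unity writes $\Phi_\infty=\sum_{j\ll K^2}\Phi_j$, where $\Phi_j$ is a bump in the variables $(K^3x_0-j,K^3x_1,K^3x_2)$. The generator $\mathcal D$ of $\bn(K^6s)$ is multiplication by $2\pi iK^6Q$. Hence $(1+|j|)^{-1}(\mathcal D-2\pi ij^2)\Phi_j$ is again such a bump. We apply Lemma \ref{orth} to each range $J\le\pm j<2J$, with $\delta=J$.

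It now suffices to bound
$$\sum_j\sum_{\mu\in\Lambda_d^*/\Lambda_d}\|\Phi_j\otimes1_{M\hat\mu}\|_\circ^2$$
for each $d$ and each family of such bumps. By (W1) for the lattice $M\Lambda_d$, the sum over $\mu$ of the integrands is right invariant under $\mathcal K(N)$. So we may take $k=1$ in \eqref{siegel}. By (W2), the archimedean function at that point is
$$(v/N)^{3/4}K^{-9/2}\,\Psi_{j,\vartheta}\big(x\sqrt{v/N}\big),$$
with $\Psi_{j,\vartheta}$ as in \eqref{atom}. Apply Parseval in the unipotent variable, and then Lemma \ref{coeff} with $\rho=\sqrt{m/v}$. We obtain
$$\|\Phi\|_\circ^2\prec\frac1{N^{3/2}K^9}\int_{1/2}^\infty\frac{\sqrt v+K^2\sqrt m}{(1+v/(K^4m))^{1/2+\epsilon}}\,\frac{dv}v\prec\frac{\sqrt m}{N^{3/2}K^7}=\frac1{NMK^7}.\qedhere$$
\end{proof}

\section{The bound via Fourier expansions}
It remains to treat points that lie high in a cusp.

\begin{proposition}\label{fourier}
If \eqref{bulk} fails, then $|\varphi(g)|^4\prec NK^4/(b^2r)$.
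\end{proposition}

As in \cite{S1,S2}, we use the periodicity of the modulus of the local Whittaker functions. A \emph{density of period $p^j$} is a nonnegative function on $\Q_p^\times$ that has integral one and is invariant under the units congruent to $1$ modulo $p^j$.

\begin{lemma}\label{whit}
Let $p^k\,\|\,N$ with $k\ge1$. Let $U=\pi_p(h)v$, where $v$ is the unit newvector and $h\in\GL_2(\Q_p)$.
\begin{enumerate}
\item $|U|^2$ is a density of period $p^{\lfloor k/2\rfloor}$.
\item If $p$ is odd and $\ell=p^\nu>1$ satisfies $\ell^4\mid N$, then $|U|^2$ is at most $O(\nu)$ times a density of period $p^{\lfloor k/2\rfloor}/\ell$.
\item If $p$ is odd and $k=2$, then $|U|^2\ll p^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $w=h^{-1}\mat0100h$. We claim that every Eichler order $E$ of level $p^j$ contains an element $\beta$ with
$$h\beta h^{-1}=\begin{pmatrix}p^{\lfloor j/2\rfloor}&*\\0&0\end{pmatrix}.$$
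Choose coordinates with $E=\mat{\Z_p}{\Z_p}{p^j\Z_p}{\Z_p}$. After conjugating by $\mat01{p^j}0$ if necessary, the kernel of $w$ is spanned by a column $(1,c)^T$ with $v_p(c)\ge j/2$. Then $\beta=p^{\lfloor j/2\rfloor}\mat10c0$ works.

(1) The vector $v$ is fixed by the units of an Eichler order of level $p^k$. Apply those of the form $1+x\beta$ with $x\in\Z_p$.

(2) The lattice $\mathfrak J$ of Proposition \ref{eigen} is $\ell E$, where $E$ is an Eichler order of level $p^k/\ell^4$. Let $U_u$ be $\pi_p(h)v_u$ scaled to norm one. Applying the elements $1+x\ell\beta$ shows that $|U_u|^2$ is a density of period $p^{\lfloor k/2\rfloor}/\ell$.

Take a multiple of $w$ that is primitive in $\mathfrak J$. It is nilpotent, so its coordinates $x_1,x_2$ are not both divisible by $p$. By Proposition \ref{eigen}, the functions $U_u$ and $U_{u'}$ have disjoint supports unless
$$(u-u')(x_1uu'-\Delta x_2)\equiv0\pmod\ell.$$
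Let $n(u)$ count the solutions $u'$ modulo $\ell$. If $p\mid x_1x_2$, then $n(u)=1$. Otherwise $n(u)\le2\gcd(x_1u^2-\Delta x_2,\ell)$. In both cases the mean of $n(u)$ is $O(\nu)$. By Cauchy--Schwarz, $|U|^2$ is at most the mean of $n(u)|U_u|^2$, which proves (2).

(3) Translate $v$, and adjust $h$, so that $v$ is fixed by the elements of $\GL_2(\Z_p)$ that are diagonal modulo $p$. Replacing $h$ by some $\ba(c)h$, we may assume that $w=(w_{ij})$ is primitive in $M_2(\Z_p)$. If $p\mid w_{12}w_{21}$, then $v$ is fixed by the units of an order containing $\beta/p$. In that case $|U|^2$ has period $1$, and $|U|\le1$.

Suppose that $p\nmid w_{12}w_{21}$. Regard $C(\gamma)=|\langle\pi_p(\gamma)v,v\rangle|$ as a function on $\PGL_2(\mathbb F_p)$. The function $U$ is supported in $p^{-1}\Z_p$, so (1) gives
$$|U(y)|^2\le p\int_{y+\Z_p}|U|^2\,d^\times y'\le\sum_{x\bmod p}C(1+xw).$$
Under the upper unipotent subgroup, $v$ splits into $p-1$ eigenvectors with equal norms and distinct characters. Averaging over that subgroup gives $\sum_\gamma C(\gamma)^2\ll p^2$.

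The function $C$ is constant on double cosets of the diagonal torus. For all but three values of $x$, the double coset of $1+xw$ has $(p-1)^2$ elements and determines $x^2w_{12}w_{21}$. Hence $\sum_xC(1+xw)^2\ll1$, and (3) follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fourier}]
Let $w\in L$ be primitive and isotropic, with $|x_0(w)|<K^{-2}$. Then $w$ is an integral matrix, and $1+M\hat\Z w$ fixes $\varphi$. Choose $\gamma\in\GL_2(\Q)$ with $\gamma w\gamma^{-1}=\mat0100$. Expand $\varphi(g)=\varphi(\gamma g)$ in its Whittaker series. The frequencies lie in $M^{-1}\Z$.

The Iwasawa height of $\gamma g$ at infinity is $\asymp|x_0(w)|^{-1}>K^2$. The unit spherical Whittaker function of $\pi_\infty$ is $O(\lambda^{1/12})=O(K^{1/2})$, and it decays exponentially beyond $O(K^3)$. So the frequencies larger than $ZK$ are negligible.

Write the remaining frequencies as $n\xi$, where $n\le ZKM$ is positive and prime to $N$, and $\xi$ is one of $\prec1$ $S$-units. As $w$ is primitive in $M_2(\Z_p)$ for $p\nmid N$, the places outside $S$ contribute a factor of modulus $|\lambda_f(n)|n^{-1/2}$. By \eqref{HL} and Cauchy--Schwarz,
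$$|\varphi(g)|^2\prec1+K\max_\xi\sum_{\substack{n\le ZKM\\(n,N)=1}}\ \prod_{p\mid N}|U_p(n\xi)|^2,$$
where each $U_p$ is as in Lemma \ref{whit}.

Let $r'$ be the product of the primes $p\mid r$ with $p^2\,\|\,N$. At these primes use part (3) of the lemma. At $p\mid b$ use part (2), with $\ell$ the $p$-part of $b$. At primes $p\mid r$ with $p^4\mid N$ use part (2) with $\ell=p$. At all other primes use part (1).

The product $\Pi$ of the periods at the primes not dividing $r'$ is at most $\sqrt N/(b\sqrt{rr'})$. The product of the corresponding densities has sum at most $\Pi$ over a full period. Therefore
$$|\varphi(g)|^2\prec K\sqrt{r'}\,(KM+\Pi)\ll\frac{K^2\sqrt N}{b\sqrt r},$$
where we used $\sqrt N\ge b^3qr$.
\end{proof}

\section{Proof of the main result}
We claim that for every $g\in\SL_2(\R)$,
\begin{equation}\label{final}
|\varphi(g)|^4\prec\frac{NK^5}b\Big(\frac1q+\frac qr\Big).
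\end{equation}
If \eqref{bulk} fails, this follows from Proposition \ref{fourier}. So assume \eqref{bulk}, and let $\phi,\Phi$ be as in Proposition \ref{lower}.

On the support of $\Phi$ we have $Q\ll K^{-2}$ at infinity, and $Q\in M^2\Z_p$ for $p\mid M$. Choose the bump $\eta$ so that $\eta(K^2Q)=1$ on this support. Let $\mathcal P$ be the operator that averages right translates by $\bn(M^{-2}\Z_p)$ for each $p\mid M$, and integrates the real translates by $\bn(K^2s)$ against the Fourier transform of $\eta$.

Then $\mathcal P$ is self-adjoint and fixes $\theta^*(\Phi)$. It sends $\varphi_{W^0}\overline{\theta(\phi)}$ to $F(\Xi)$, with $\Xi$ as in \eqref{Xi}. Together with \eqref{subtract}, this gives
$$\int_{[\SL_2]}\theta(\phi)\theta(\Phi)\overline{\varphi_{W^0}}=\int_{[\SL_2]}\theta^*(\Phi)\overline{F(\Xi)}.$$
Apply Cauchy--Schwarz with the weight $\hgt_*^{1/2+\epsilon}$. Propositions \ref{lower}, \ref{ternary} and \ref{unary} yield
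$$|\varphi(g)|^4\prec(NMK^7)^2\cdot\frac1{NMK^7}\cdot\frac{1+q^2/r}{(KM)^2}=\frac{NK^5}{bq}\Big(1+\frac{q^2}r\Big),$$
which is \eqref{final}. Theorem \ref{main} now follows from \eqref{norm}, since $K^{5/4}\asymp\lambda^{5/24}$.

To prove Corollary \ref{cor}(1), use the smoothness of $s$ to choose $q\mid s$ with $s^{1/3}y^{-2/3}\le q\le s^{1/3}y^{1/3}$, and put $r=s/q$. Then $1/q+q/r\le2y^{2/3}s^{-1/3}$, and the theorem gives the bound.

For part (2), let $s$ be the product of the primes whose exponent in $P$ is between $2$ and $5$, and let $b^6$ be the largest sixth power dividing $P$. Then $b^6s^2\ge P^{2/5}$, and part (1) applies. \qed

\end{document}
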